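\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\rm (\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Master fields for the matrix $\Phi^4$-model on $\R^3$\\ at arbitrary 't~Hooft coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct planar ($N=\infty$) limits of the Hermitian $N\times N$ matrix $\Phi^4$-model on $\R^3$, for every positive 't~Hooft coupling $\lambda$ and every value of the mass parameter.
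We start from the renormalized model on a periodic lattice.
By combining the Dyson-Schwinger equations with reflection positivity we show that every large $N$ limit point is a mixture of factorizing states (master fields), each of which is translation invariant and reflection positive.
We then couple the interacting field with the free field by a stochastic control in the scale parameter, and prove estimates which are uniform in $N$, in the lattice spacing and in the volume.
They allow us to remove both cut-offs along subsequences.
Every resulting field is translation invariant and reflection positive, and apart from its constant mode it consists of bounded operators.
It is not semicircular: $\lambda$ can be recovered from its fourth free cumulant at short distances.
For sufficiently negative mass parameter it has long-range order.
\end{abstract}

{\bf AMS Classification Numbers:} 81T08, 81T32, 46L54, 60B20, 81S20, 93E20

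\section{Introduction}

\subsection{Background}

The subject of this paper is the Euclidean quantum field on $\R^3$ with values in the Hermitian $N\times N$ matrices which is described by the heuristic measure
\begin{equation}\label{eq:heur}
\exp\Big\{-N\int_{\R^3}{\rm Tr}\Big(\frac12|\nabla\phi|^2+\frac{1+m}2\phi^2+\frac\lambda4\phi^4\Big)dx\Big\}\,d\phi ,
\end{equation}
in the limit $N\to\infty$ with $\lambda>0$ and $m\in\R$ fixed.
We first explain where this limit comes from and what is known about it.

It was observed by 't~Hooft \cite{tH1} that only planar Feynman graphs survive in this limit.
Br\'ezin, Itzykson, Parisi and Zuber \cite{BIPZ} summed these graphs for \eqref{eq:heur} in the dimensions $0$ and $1$, where the model reduces to its eigenvalues.
No such reduction is available in higher dimensions.
Witten \cite{Wi} proposed that, also outside perturbation theory, the functional integral concentrates on a single translation invariant configuration, the \emph{master field}, so that expectations of products of traces factorize.
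Operator, classical and stochastic descriptions of this object were developed in \cite{Ha}, \cite{Ya} and \cite{GrHa}, respectively.
After Voiculescu's work \cite{Vo} it was understood that a master field is a family of elements of a tracial noncommutative probability space, and that the planar counterparts of Gaussian fields are the semicircular fields (see \cite{GoGr} and \cite{Do}).
The constructive problem is thus to obtain from \eqref{eq:heur} a non-semicircular field of this kind, without cut-offs and without restriction on the parameters.

The number of planar graphs grows only exponentially with the order.
This was used by 't~Hooft \cite{tH2} and Rivasseau \cite{Ri} to construct planar theories from their graphs at small coupling, even in four dimensions.
For finitely many matrices the large $N$ limit is well understood when the potential is nearly quadratic or convex (see \cite{GM1} and \cite{GS}).
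For general confining potentials Guionnet and Maurel-Segala \cite{GM2} proved that the limit points are bounded and solve the Dyson-Schwinger equations.
These equations can have many solutions.
For lattice fields, moreover, the resulting bounds depend on the lattice spacing.
In gauge theory master fields have been constructed on the plane \cite{Le}, and on the lattice at small inverse coupling (see \cite{Ch} and \cite{Lem}).
For vector-valued fields, whose large $N$ limit is Gaussian, much more is known; see \cite{Ku}, \cite{SSZZ}, \cite{SZZ} and \cite{DS}.

Let us turn to the ultraviolet problem.
For $N=1$, \eqref{eq:heur} is the $\Phi^4_3$-model, constructed in \cite{GJ}, \cite{FO}, \cite{MS} and \cite{BFS}.
Constructions for all couplings by stochastic quantization were given by Gubinelli and Hofmanov\'a \cite{GH} and by Albeverio and Kusuoka \cite{AK}.
Barashkov and Gubinelli \cite{BG} introduced a method based on stochastic control in the scale parameter, which was applied to the phase transition in \cite{CGW}.
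These stochastic methods use Besov norms of renormalized products of the free field $W$.
In the matrix case the products contain insertions, as in $z\mapsto WzW$, and they would have to be estimated as operators in $z$, uniformly in $N$.
The work closest to ours is the one by Chandra, Hairer and Peev \cite{CHP}.
They deal with such insertions by a new Banach algebra norm, and solve the $\Phi^4_3$-equation driven by $q$-Gaussian noise, in particular by semicircular noise.
Their solutions are local in time, on the torus, and so do not yet provide a Euclidean field.
We do not know of any earlier construction of the planar limit of \eqref{eq:heur} beyond small coupling.

In the present paper we give such a construction for all $\lambda>0$ and $m\in\R$.
Two new arguments are needed.
The first one concerns the ultraviolet problem.
We use the variational setting and the change of variables of \cite{BG}, but at the scale $t$ we freeze the unknown field at the much earlier scale $t^{3/5}$.
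The cancellation of the divergences then follows from independence.
No Besov norms of renormalized products are required, and all remaining estimates follow from H\"older's inequality for a trace, which does not involve $N$.
The second argument concerns factorization.
At $N=\infty$ the Dyson-Schwinger equations determine all traces from those on two adjacent lattice planes.
A random object with this property can be reflection positive only if each of its realizations is reflection invariant.

\subsection{Setting and main theorems}\label{sec:main}

Let $\eps\in\{2^{-n};n\geq1\}$, $L\in\{2,4,6,\dots\}$ and $\Lambda:=(\eps\mathbb Z/L\mathbb Z)^3$.
We write $\int_\Lambda dx$ for $\eps^3\sum_{x\in\Lambda}$, and take kernels and convolutions with respect to this measure.
Let $\triangle$ be the nearest neighbour Laplacian on $\Lambda$, let $C(x-y)$ be the kernel of $C:=(1-\triangle)^{-1}$, and put
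\[
a:=C(0),\qquad b:=\int_\Lambda C(x)^3dx .
\]
For $g:\Lambda\to\R$ with $\int_\Lambda g\,dx=0$ let $\|g\|_{-1,\Lambda}^2:=\int_\Lambda g(-\triangle)^{-1}g\,dx$.

Let $\mathcal H_N$ be the space of Hermitian $N\times N$ matrices and $\tr:=N^{-1}{\rm Tr}$.
For $A,z,z'\in\mathcal H_N$ and $\alpha\geq0$ define
\begin{align*}
V_\alpha(A)&:=\tr A^4-\alpha\big(4\tr A^2+2(\tr A)^2\big)+\alpha^2(2+N^{-2}),\\
\Gamma(z,z')&:=(3+9N^{-2})\tr(zz')+6\tr z\,\tr z',\\
U(A)&:=\frac\lambda4V_a(A)+\frac{\lambda^2b}6\Gamma(A,A)+\frac m2(\tr A^2-a).
\end{align*}
Let $\mu^0_N$ be the Gaussian probability measure on $\mathcal H_N^\Lambda$ with density proportional to $\exp(-\frac{N^2}2\int_\Lambda\tr(\phi(1-\triangle)\phi)dx)$, and let
\begin{equation}\label{eq:mu}
\mu_N(d\phi):=\mathcal Z_N^{-1}\exp\Big(-N^2\int_\Lambda U(\phi(x))dx\Big)\mu_N^0(d\phi)
\end{equation}
with the normalizing constant $\mathcal Z_N$.
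This is \eqref{eq:heur} with its first and second order counterterms.
For $N=1$ they are the usual counterterms of the $\Phi^4_3$-model.

Let $\mathcal A_\Lambda$ be the $*$-algebra of noncommutative polynomials in self-adjoint variables $X_x$, $x\in\Lambda$.
A tracial state is a linear functional $\tau$ on $\mathcal A_\Lambda$ with $\tau(1)=1$, $\tau(P^*P)\geq0$ and $\tau(PP')=\tau(P'P)$.
The tracial states form a Polish space under pointwise convergence.
A configuration $\phi$ defines the tracial state $\tau_\phi(P):=\tr P(\phi)$, and we denote the law of $\tau_\phi$ under $\mu_N$ by $\mathbb Q_N$.
We call $\tau$ a \emph{master field on $\Lambda$} if it belongs to the support of a weak limit point of $\mathbb Q_N$ as $N\to\infty$.
The set of master fields on $\Lambda$ is denoted by $\mathfrak M_\Lambda$.

By a \emph{lattice reflection} $\theta$ we mean the reflection in a plane which is orthogonal to a coordinate axis and passes through sites or midpoints of bonds.
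We denote by $\Lambda_+$ the set of sites in one of the two corresponding closed halves of the torus.
$\theta$ acts on $\mathcal A_\Lambda$ by $\theta X_x:=X_{\theta x}$.
We write $X(g):=\int_\Lambda g(x)X_xdx$.

\begin{thm}\label{thm:lattice}
Let $\lambda>0$, $m\in\R$ and $\Lambda$ be fixed.
Then $\{\mathbb Q_N\}$ is tight, so that $\mathfrak M_\Lambda\neq\emptyset$.
If $\mathbb Q_N\to\mathbb Q$ along a subsequence, then along this subsequence
\begin{equation}\label{eq:fact}
\int\prod_{j=1}^k\tr P_j(\phi)\,\mu_N(d\phi)\longrightarrow\int\prod_{j=1}^k\tau(P_j)\,\mathbb Q(d\tau),\qquad P_1,\dots,P_k\in\mathcal A_\Lambda .
\end{equation}
Every $\tau\in\mathfrak M_\Lambda$ has the following properties.
\begin{enumerate}
\item\label{L1} $\tau$ is invariant under all translations of $\Lambda$ and all lattice reflections.
\item\label{L2} The $X_x$ are bounded operators in the GNS representation of $\tau$.
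\item\label{L3} $\tau((\theta P)^*P)\geq0$ for each lattice reflection $\theta$ and each polynomial $P$ in $\{X_x;x\in\Lambda_+\}$.
\item\label{L4} If $\int_\Lambda g\,dx=0$, then $\tau(X(g)^2)\leq\|g\|_{-1,\Lambda}^2$ and $\|X(g)\|\leq6\|g\|_{-1,\Lambda}$.
\end{enumerate}
\end{thm}

Thus the only randomness left at $N=\infty$ is the global choice of a translation invariant master field.

Next we remove the cut-offs.
Let $\mathcal S$ be the space of real Schwartz functions on $\R^3$.
For $f\in\mathcal S$ let $\hat f(k):=\int f(x)e^{-ik\cdot x}dx$ and $\|f\|_{-1}^2:=\int f(-\triangle_{\R^3})^{-1}f\,dx$, and let $f_\Lambda(x):=\sum_{y\in L\mathbb Z^3}f(x+y)$ for $x\in\Lambda$.
Put
\[
M_\Lambda:=L^{-3}\int_\Lambda X_xdx,\qquad\Psi_\Lambda(f):=\int_\Lambda f_\Lambda(x)(X_x-M_\Lambda)dx .
\]

\begin{thm}\label{thm:limit}
Let $\lambda>0$ and $m\in\R$.
Let $\Lambda_n$ be lattices with $\eps_n\to0$ and $L_n\to\infty$, and let $\tau_n\in\mathfrak M_{\Lambda_n}$ be arbitrary.
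Then there are a von Neumann algebra $\mathcal M$ with a faithful normal tracial state $\tau$, a self-adjoint $M\in L^4(\mathcal M,\tau)$, and a linear map $\Psi$ from $\mathcal S$ to the self-adjoint part of $\mathcal M$, with the following property.
Along a subsequence, all joint moments of $\arctan M_{\Lambda_n}$ and $\{\Psi_{\Lambda_n}(f);f\in\mathcal S\}$ under $\tau_n$ converge to those of $\arctan M$ and $\{\Psi(f);f\in\mathcal S\}$ under $\tau$.
\end{thm}

We call
\[
\Phi(f):=\Psi(f)+M\int_{\R^3}f\,dx,\qquad f\in\mathcal S,
\]
a \emph{master field of the $\Phi^4_3$-model}.
For a centred self-adjoint $X$ let $\kappa_4(X):=\tau(X^4)-2\tau(X^2)^2$ be its fourth free cumulant.
Let $\mathcal C:=(1-\triangle_{\R^3})^{-1}$.

\begin{thm}\label{thm:prop}
Every limit obtained in Theorem \ref{thm:limit} has the following properties.
\begin{enumerate}
\item\label{P1} $\tau(\Psi(f)^2)\leq\|f\|_{-1}^2$ and $\|\Psi(f)\|\leq6\|f\|_{-1}$ for $f\in\mathcal S$.
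\item\label{P2} The joint distribution of $M$ and $\{\Psi(f)\}$ does not change if every $f$ is replaced by $f\circ h$, where $h$ is a translation of $\R^3$ or a reflection in a coordinate plane.
\item\label{P3} Let $\theta$ be the reflection in $\{x_i=0\}$. Let $P$ be a polynomial in $\arctan M$ and in $\Psi(f)$, $f\in C_0^\infty(\{x_i>0\})$, and let $\theta P$ be obtained by replacing every $f$ by $f\circ\theta$. Then $\tau((\theta P)^*P)\geq0$.
\item\label{P4} Let $f\in\mathcal S\setminus\{0\}$ be even, with $\hat f$ supported in $\{1\leq|k|\leq2\}$, and let $f_R(x):=R^3f(Rx)$. Then $\tau(\Phi(f_R))=0$, and for $R\geq1$
\begin{align*}
\Big|\tau(\Phi(f_R)^2)-\int f_R\,\mathcal Cf_R\,dx\Big|&\leq c,\\
\Big|\kappa_4(\Phi(f_R))+\lambda\int(\mathcal Cf_R)^4dx\Big|&\leq cR^{11/20},
\end{align*}
where $c$ depends only on $\lambda$, $m$ and $f$. In particular,
\begin{equation}\label{eq:k4}
\lim_{R\to\infty}R^{-1}\kappa_4(\Phi(f_R))=-\lambda\int\big((-\triangle_{\R^3})^{-1}f\big)^4dx<0,
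\end{equation}
and $\Phi$ is not semicircular.
\item\label{P5} For $f,g\in\mathcal S$
\[
\lim_{|x|\to\infty}\tau\big(\Phi(f)\Phi(g(\cdot-x))\big)=\tau(M^2)\int f\,dy\int g\,dy .
\]
There is $c>0$, depending only on $\lambda$, such that $\tau(M^2)\geq c|m|-c^{-1}$ for $m\leq-1$.
\end{enumerate}
\end{thm}

By \eqref{eq:k4}, master fields with different couplings are different.
By \ref{P5}, the construction includes a phase with long-range order, which is not seen by the expansion around the massive free field.

\begin{rem}\rm
The limits are taken along subsequences, and $N\to\infty$ is taken first.
We do not prove uniqueness, rotation invariance, a mass gap, or the boundedness of $M$.
The order of the limits matters only for Theorem \ref{thm:lattice}: the estimates in Theorem \ref{thm:unif} and Proposition \ref{prop:four} hold for $\mu_N$ itself, uniformly in all three parameters $N$, $\eps$ and $L$.
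\end{rem}

Let us specify what we take from earlier work.
The control problem and the two changes of the drift in Section \ref{sec:control} are those of \cite{BG}, with a different choice of the low frequency part.
The moment bounds in Section \ref{sec:largeN} follow the lines of \cite{GM2}.
The bounds in Theorem \ref{thm:lattice}\ref{L4}, and the derivation of long-range order from them, rest on the method of Fr\"ohlich, Simon and Spencer \cite{FSS}.
The detection of the interaction by the four-point function of a high frequency block is the method of \cite{GH}; as in \cite{AK}, we apply it with only $L^2$- and $L^4$-control of the remainder.

The paper is arranged as follows.
Section \ref{sec:norms} contains the norms and the decomposition in scales.
In Section \ref{sec:gauss} we study the Wick polynomials of the free field and prove the estimates with a frozen insertion.
In Section \ref{sec:control} we transform the control problem so that all divergences cancel, and in Section \ref{sec:unif} we deduce the uniform bounds.
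Theorem \ref{thm:lattice} is proved in Section \ref{sec:largeN}, which does not depend on Sections \ref{sec:norms}--\ref{sec:unif}.
Theorems \ref{thm:limit} and \ref{thm:prop} are proved in Section \ref{sec:cont}.

\section{Noncommutative $L^p$-norms and the decomposition in scales}\label{sec:norms}

In Sections \ref{sec:norms}--\ref{sec:unif} the constants in $\lesssim$ and $O(\cdot)$ may depend on $\lambda$, on the function $\rho$ fixed below and on the exponents of the norms.
They never depend on $N$, $\eps$, $L$, the scale parameters or the drift.
A dependence on $m$ will be mentioned.

For random matrix-valued fields $A,A'$ on $\Lambda$ we define
\[
\la A,A'\ra:=E\Big[L^{-3}\int_\Lambda\tr(A(x)A'(x))dx\Big],\qquad
\|A\|_p^p:=E\Big[L^{-3}\int_\Lambda\tr|A(x)|^pdx\Big],
\]
and $\Gamma\la A,A'\ra:=E[L^{-3}\int_\Lambda\Gamma(A(x),A'(x))dx]$.
Note that these quantities include the expectation.
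The $\|\cdot\|_p$ are the $L^p$-norms of a tracial state.
Hence they increase with $p$ and satisfy H\"older's inequality with constant $1$, for products in any order (see \cite{PX}).
In particular
\begin{equation}\label{eq:interp}
|\Gamma\la A,A'\ra|\leq18\|A\|_2\|A'\|_2,\qquad\|A\|_{20/9}\leq\|A\|_2^{4/5}\|A\|_4^{1/5}.
\end{equation}
They are also invariant under translations of $A$, so that $\|g*A\|_p\leq\|g\|_{L^1(\Lambda)}\|A\|_p$.

The momenta on $\Lambda$ are $k\in(2\pi L^{-1}\mathbb Z)^3\cap(-\pi/\eps,\pi/\eps]^3$.
The symbol $|k|_\eps^2$ of $-\triangle$ satisfies $\frac2\pi|k|\leq|k|_\eps\leq|k|$.
Let $D:=(1-\triangle)^{1/2}$, so that $1\leq D\leq4/\eps$.
We say that $A$ has \emph{frequencies at most $t$} if $A=\mathbb I_{[0,t]}(D)A$.

Fix a smooth nonincreasing function $\rho$ on $[0,\infty)$ with $\rho=1$ on $[0,1/2]$ and $\rho=0$ on $[1,\infty)$.
For $t\geq1$ let
\[
C_t:=\rho(D/t)D^{-2},\qquad J_t:=(\dot C_t)^{1/2},\qquad S_t:=\rho(2D/t),\qquad a_t:=C_t(0),
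\]
where the dot is the derivative in $t$.
We have $C_1=0$, and $S_t=0$ for $t\leq2$.
For $t\geq16/\eps$ we have $C_t=C$ and $S_t=1$.
The symbol of $J_t$ is supported in $\{t/2\leq D\leq t\}$, and hence
\begin{equation}\label{eq:supp}
S_tJ_r=0\quad(r\geq t),\qquad(1-S_t)J_r=\dot S_tJ_r=0\quad(r\leq t/4).
\end{equation}

\begin{lem}\label{lem:kernel}
For $t\geq1$ the following hold, with constants independent of $p\in[1,\infty)$.
\begin{enumerate}
\item $|C_t(x)|\leq a_t\lesssim t$ and $\int_\Lambda(1+t|y|)|\dot C_t(y)|dy\lesssim t^{-3}$.
\item $\|J_tA\|_2\lesssim t^{-3/2}\|A\|_2$ and $\|S_tA\|_p+t\|\dot S_tA\|_p+t^3\|\dot C_tA\|_p\lesssim\|A\|_p$.
\item If $A$ has frequencies at most $t$, then $\|A(\cdot+y)-A\|_2\lesssim t|y|\,\|A\|_2$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $a_t\leq L^{-3}\sum_{|k|_\eps\leq t}(1+|k|_\eps^2)^{-1}\lesssim t$.
The bound for $J_t$ and (iii) follow from Plancherel's theorem.
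For the other bounds we may assume $t\leq16/\eps$.
Each of $S_t$, $t\dot S_t$ and $t^3\dot C_t$ has a symbol $\chi((1+|k|_\eps^2)/t^2)$ with a fixed smooth compactly supported $\chi$.
This symbol is smooth and periodic in $k$, it is supported in $|k|\lesssim t$, and its derivatives of order $j$ are $O(t^{-j})$.
By integration by parts, its kernel on $\eps\mathbb Z^3$ is $O(t^3(1+t|y|)^{-5})$.
The kernel on $\Lambda$ is the periodization of this kernel, and the bounds follow by summation.
\end{proof}

\section{The Gaussian martingale and its Wick polynomials}\label{sec:gauss}

In this section we introduce the free field as a martingale in the scale parameter.
For $A,z\in\mathcal H_N$ let
\[
T_\alpha(A):=A^3-\alpha(2A+\tr A),\qquad H_\alpha(A)z:=A^2z+AzA+zA^2-\alpha(2z+\tr z),
\]
where scalars stand for multiples of the identity matrix.
$H_\alpha(A)$ is a symmetric operator on $\mathcal H_N$, and
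\begin{equation}\label{eq:taylor}
\tfrac14V_\alpha(A+z)=\tfrac14V_\alpha(A)+\tr(T_\alpha(A)z)+\tfrac12\tr(zH_\alpha(A)z)+\tr(Az^3)+\tfrac14\tr z^4 .
\end{equation}
We say that jointly Gaussian centred Hermitian matrices $\xi,\xi'$ have \emph{covariance} $\gamma$ if $E[\xi_{ij}\xi'_{kl}]=\gamma N^{-1}\delta_{il}\delta_{jk}$.
For $\xi'=\xi$ we call $\gamma$ the variance.

\begin{lem}\label{lem:wick}
Let $\xi,\xi'$ have variances $\alpha,\alpha'$ and covariance $\gamma$, and let $z,z'\in\mathcal H_N$.
Then $(E\tr|\xi|^p)^{1/p}\leq(2p\alpha)^{1/2}$ for $p\geq1$.
The entries of $H_\alpha(\xi)z$, $T_\alpha(\xi)$ and $V_\alpha(\xi)$ belong to the homogeneous Wiener chaos of order $2$, $3$ and $4$, respectively, and
\begin{align}
E\tr\big[(H_\alpha(\xi)z)(H_{\alpha'}(\xi')z')\big]&=\gamma^2\Gamma(z,z'),\label{eq:HH}\\
E\tr\big[T_\alpha(\xi)T_{\alpha'}(\xi')\big]&=(1+5N^{-2})\gamma^3.\label{eq:TT}
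\end{align}
\end{lem}

\begin{proof}
Each of the $(2k-1)!!$ pairings contributes at most $\alpha^k$ to $E\tr\xi^{2k}$.
This gives the first bound.
The terms subtracted in $H_\alpha$, $T_\alpha$ and $V_\alpha$ are those of the Wick ordering, as one sees from $E[\xi z\xi]=\alpha\tr z$.
Hence only pairings between $\xi$ and $\xi'$ occur in \eqref{eq:HH} and \eqref{eq:TT}.
The two such pairings in $\tr(\xi A_1\xi A_2\xi'A_3\xi'A_4)$ give
\[
\gamma^2\tr(A_1A_3)\tr A_2\tr A_4+\gamma^2N^{-2}\tr(A_1A_4A_3A_2).
\]
The left-hand side of \eqref{eq:HH} consists of nine traces of this form.
The first summand equals $\gamma^2\tr(zz')$ for three of them and $\gamma^2\tr z\tr z'$ for the other six.
The second summand is always $\gamma^2N^{-2}\tr(zz')$.
In \eqref{eq:TT} one of the six pairings is planar and the others have genus one.
\end{proof}

Let $(B_t)_{t\geq1}$, $B_1=0$, be a standard Brownian motion with respect to a filtration $(\mathcal F_t)$, in the space $\mathcal H_N^\Lambda$ with the inner product $N^2\int_\Lambda\tr(\phi\phi')dx$.
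Define
\[
W_t:=\int_1^tJ_rdB_r,\quad T_t:=T_{a_t}(W_t),\quad H_t:=H_{a_t}(W_t),\quad Y_t:=-\lambda\int_1^t\dot C_rT_r\,dr ,
\]
where $T_{a_t}$ and $H_{a_t}$ are applied at each site.
All processes below are constant for large $t$, and we omit the index $t$ for their final values.
The matrices $W_t(x)$ and $W_t(y)$ have covariance $C_t(x-y)$, and $W$ has the law $\mu^0_N$.
Being Wick polynomials of $W_t$, the processes $T_t$ and $H_t$ are martingales.
Lemmas \ref{lem:kernel} and \ref{lem:wick} and H\"older's inequality give
\begin{gather}
\|W_t\|_p\lesssim t^{1/2},\quad\|T_t\|_p\lesssim t^{3/2},\quad\|\dot Y_t\|_p\lesssim t^{-3/2},\quad\|Y_t\|_p\lesssim1,\quad\|Y-Y_t\|_p\lesssim t^{-1/2},\label{eq:gauss}\\
\|H_tz\|_q\lesssim\Big(\frac1q-\frac1p\Big)^{-1}t\,\|z\|_p,\qquad1\leq q<p<\infty.\label{eq:H}
\end{gather}
Here $z$ is any random field, and the constant in \eqref{eq:H} is independent of $p$ and $q$.
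Let
\begin{equation}\label{eq:beta}
\beta_t:=\int_\Lambda\dot C_t(y)C_t(y)^2dy,\quad\mbox{so that}\quad|\beta_t|\lesssim t^{-1},\quad\int_1^\infty\beta_t\,dt=\frac b3 .
\end{equation}

\emph{From now on $s$ always stands for $t^{3/5}$.}
The next proposition replaces the estimates of renormalized products in Besov spaces.

\begin{prop}\label{prop:freeze}
Let $t\geq1$.
Let $z$ be an $\mathcal F_s$-measurable Hermitian field with frequencies at most $s$ and $\|z\|_4<\infty$.
Then
\begin{enumerate}
\item\label{F1} $\|J_tH_tz\|_2^2=\beta_t\Gamma\la z,z\ra+O(t^{-11/10}\|z\|_4^2)$,
\item\label{F2} $\la H_tz,\dot C_tT_t\ra=\beta_t\Gamma\la z,W_s\ra+O(t^{-11/10}\|z\|_4)$,
\item\label{F3} $\la W_t,z^i(\dot C_tT_t)z^{2-i}\ra=O(t^{-11/10}\|z\|_4^2)$ for $i=0,1,2$.
\end{enumerate}
\end{prop}

\begin{proof}
The field $\hat W:=W_t-W_s$ is independent of $\mathcal F_s$ and has the covariance $\hat C:=C_t-C_s$.
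Let $\hat T$ and $\hat H$ be its Wick polynomials.
Let $\Pi$ be the sum of the products of $\hat W$, $W_s$ and $z$ in the six possible orders.
Then
\begin{equation}\label{eq:binom}
H_tz=\hat Hz+\Pi+H_sz,\qquad T_t=\hat T+\hat HW_s+H_s\hat W+T_s .
\end{equation}
Conditionally on $\mathcal F_s$, the terms on the right-hand sides lie in the chaoses of order $2,1,0$ and $3,2,1,0$ of $\hat W$.

Let $z'$ satisfy the same assumptions as $z$.
By conditioning on $\mathcal F_s$ and \eqref{eq:HH},
\begin{equation}\label{eq:main}
\begin{aligned}
\la\hat Hz,\dot C_t\hat Hz'\ra&=\int_\Lambda\dot C_t(y)\hat C(y)^2\,\Gamma\la z,z'(\cdot+y)\ra dy\\
&=\beta_t\Gamma\la z,z'\ra+O(st^{-2}\|z\|_2\|z'\|_2).
\end{aligned}
\end{equation}
In the last step we used Lemma \ref{lem:kernel}(i), (iii) and $|\hat C^2-C_t^2|\lesssim st$.

By \eqref{eq:binom} we have $\|(H_t-\hat H)z\|_2\lesssim(st)^{1/2}\|z\|_4$.
So, replacing $H_t$ by $\hat H$ in \ref{F1} gives an error of order $t^{-3}\,t\,(st)^{1/2}\|z\|_4^2=t^{-6/5}\|z\|_4^2$.
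Now \ref{F1} follows from \eqref{eq:main}.

In \ref{F2} only terms of equal order in \eqref{eq:binom} contribute.
Thus the left-hand side equals
\[
\la\hat Hz,\dot C_t\hat HW_s\ra+\la\Pi,\dot C_tH_s\hat W\ra+\la H_sz,\dot C_tT_s\ra .
\]
By H\"older's inequality the last two terms are $O(t^{-2}s^{3/2}\|z\|_4)$.
The error in \eqref{eq:main} with $z'=W_s$ has the same bound, and $t^{-2}s^{3/2}=t^{-11/10}$.

For \ref{F3}, note that $\|T_t-\hat T\|_p\lesssim ts^{1/2}$.
Replacing $(W_t,T_t)$ by $(\hat W,\hat T)$ gives an error of order $t^{-3/2}s^{1/2}\|z\|_4^2=t^{-6/5}\|z\|_4^2$.
After this replacement the expectation vanishes, because the first and third chaoses are orthogonal.
\end{proof}

\section{The control problem and its transformation}\label{sec:control}

In this section we write the interacting field as $W$ plus a drift term, and remove the divergences from the associated cost.
A progressively measurable $\mathcal H_N^\Lambda$-valued process $u$, vanishing for $t\geq16/\eps$, is called \emph{admissible} if
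\[
\int_1^\infty\|u_t\|_2^2dt<\infty\quad\mbox{and}\quad\|Z\|_4<\infty,\qquad\mbox{where}\quad Z_t:=\int_1^tJ_ru_rdr .
\]
The filtered probability space is allowed to depend on $u$.
Define
\[
F(u):=E\Big[L^{-3}\int_\Lambda U(W(x)+Z(x))dx\Big]+\frac12\int_1^\infty\|u_t\|_2^2dt=F_0(u)+\frac m2F_1(u),
\]
where $F_1(u):=\|W+Z\|_2^2-a$ and $F_0$ does not depend on $m$.

We shall need the estimates not only for $\mu_N$ but also for its conditioned versions.
Let $\mathcal P_N$ be the set of the measures $\mu_N(\,\cdot\,|\mathcal O)$, where $\mathcal O$ is a Borel set with $\mu_N(\mathcal O)\geq e^{-N^2L^3}$.
It contains $\mu_N$.

\begin{prop}\label{prop:follmer}
For each $\nu\in\mathcal P_N$ there is an admissible $u$ such that $W+Z$ has the law $\nu$, and $F(u)\leq F(u')+1$ for all admissible $u'$.
\end{prop}

\begin{proof}
We use the following two facts, which go back to F\"ollmer and underlie the formula of Bou\'e and Dupuis \cite{BD}; see \cite{Leh}.
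The relative entropy of the law of a Brownian motion with an adapted drift, with respect to the Wiener measure, is at most half the expected squared Cameron-Martin norm of the drift.
Conversely, every law of finite relative entropy is realized by a Brownian motion with an adapted drift for which equality holds.
In our normalization half the expected squared norm is $\frac12N^2L^3\int\|u_t\|_2^2dt$.

Let $\nu'$ be the law of $W+Z$ for the drift $u'$.
Since relative entropy decreases under measurable maps, the first fact and \eqref{eq:mu} give
\[
N^2L^3F(u')\geq\Ent(\nu'|\mu_N)-\log\mathcal Z_N\geq-\log\mathcal Z_N .
\]
We apply the second fact to the path measure with the bounded density $(d\nu/d\mu_N^0)(W)$.
We get $u$ such that $W+Z$ has the law $\nu$ and
\[
N^2L^3F(u)=\Ent(\nu|\mu_N)-\log\mathcal Z_N\leq N^2L^3-\log\mathcal Z_N .
\]
This $u$ is admissible, because $\nu$ has finite moments.
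\end{proof}

For an admissible $u$ we define
\begin{gather*}
w_t:=u_t+\lambda J_tT_t,\qquad K_t:=\int_1^tJ_rw_rdr=Z_t-Y_t,\qquad\tilde Z_t:=Y_t+S_tK,\\
l_t:=w_t+\lambda J_tH_t\tilde Z_s,\qquad\cE=\cE(u):=1+\|Z\|_4^4+\int_1^\infty\|l_t\|_2^2dt<\infty .
\end{gather*}
We put $K_t=Y_t=0$ for $t<1$.
By \eqref{eq:supp}, $S_tK=S_tK_t$ and $\dot S_tK=\dot S_tK_t$.
Hence $\tilde Z_t$ is adapted and has frequencies at most $t$.
It runs from $0$ to $Z$, and unlike $Z_t$ it is controlled in $\|\cdot\|_4$ by its final value.

\begin{lem}\label{lem:K}
For $t\geq1$ we have
\begin{align}
\|S_tK\|_4+t\|\dot S_tK\|_4+\|\tilde Z_t\|_4&\lesssim\cE^{1/4},\label{eq:K1}\\
\|K-K_t\|_2+\|K-S_tK\|_2+t\|\dot S_tK\|_2&\lesssim t^{-19/20}\cE^{1/2},\label{eq:K2}\\
\|\dot S_tK\|_{20/9}&\lesssim t^{-7/4}\cE^{9/20},\label{eq:K3}\\
\|Z-\tilde Z_t\|_2&\lesssim t^{-1/2}\cE^{1/2}.\label{eq:K4}
\end{align}
Moreover,
\begin{equation}\label{eq:F1}
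\big|F_1(u)-\|Z\|_2^2\big|\lesssim\int_1^\infty t^{-1}\|w_t\|_2dt\lesssim\cE^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
\eqref{eq:K1} follows from $K=Z-Y$, Lemma \ref{lem:kernel} and \eqref{eq:gauss}.
Together with \eqref{eq:H} it gives
\begin{equation}\label{eq:w}
\|w_t-l_t\|_2\lesssim t^{-1/2}\cE^{1/4},\quad\mbox{and hence}\quad\int_1^\infty t^{-1/10}\|w_t\|_2^2dt\lesssim\cE .
\end{equation}
By the Cauchy-Schwarz inequality,
\[
\|K-K_t\|_2\lesssim\int_t^\infty r^{-3/2}\|w_r\|_2dr\lesssim t^{-19/20}\cE^{1/2}.
\]
By \eqref{eq:supp}, $1-S_t$ and $\dot S_t$ annihilate $K_{t/4}$, and so we get the other two bounds in \eqref{eq:K2}.
\eqref{eq:K3} follows from \eqref{eq:K1}, \eqref{eq:K2} and \eqref{eq:interp}, and \eqref{eq:K4} follows from \eqref{eq:K2} and \eqref{eq:gauss}.
Finally, $\|W\|_2^2=a$ and $\la W,Y\ra=0$.
Therefore $F_1(u)-\|Z\|_2^2=2\la W,K\ra=2\int\la W_t,J_tw_t\ra dt$, and \eqref{eq:F1} follows from \eqref{eq:gauss} and \eqref{eq:w}.
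\end{proof}

\begin{thm}\label{thm:renorm}
There is a number $c_*$, depending on $N$, $\Lambda$ and $\lambda$ but not on $u$, such that for all admissible $u$
\[
F_0(u)=c_*+\frac\lambda4\|Z\|_4^4+\frac12\int_1^\infty\|l_t\|_2^2dt+O(\cE^{19/20}).
\]
\end{thm}

\begin{proof}
We write $\equiv$ for equality up to terms independent of $u$ and terms which are $O(\cE^{19/20})$.
Integrals over scales are over $[1,\infty)$ unless indicated.
When $W$, $T$ or $H$ is paired with $\mathcal F_t$-measurable fields, it can be replaced by $W_t$, $T_t$ or $H_t$.
The integrability needed for this follows in each case from H\"older's inequality.
By \eqref{eq:taylor},
\begin{equation}\label{eq:F0}
\begin{aligned}
F_0(u)\equiv{}&\lambda\la T,Z\ra+\frac12\int\|u_t\|_2^2dt+\frac\lambda2\la Z,HZ\ra+\lambda\la W,Z^3\ra+\frac\lambda4\|Z\|_4^4\\
&+\frac{\lambda^2b}3\Gamma\la K,W\ra+\frac{\lambda^2b}6\Gamma\la Z,Z\ra .
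\end{aligned}
\end{equation}
Since $\la T,Z\ra=\int\la J_tT_t,u_t\ra dt$, we have
\begin{equation}\label{eq:step0}
\lambda\la T,Z\ra+\frac12\int\|u_t\|_2^2dt\equiv\frac12\int\|w_t\|_2^2dt .
\end{equation}

\emph{Step 1: the cubic term.}
We have
\[
\la W,Z^3\ra=\sum_{i=0}^2\int\big\la W_t,\tilde Z_t^i(\dot Y_t+\dot S_tK)\tilde Z_t^{2-i}\big\ra dt .
\]
Since $\frac9{20}+\frac14+\frac14<1$, \eqref{eq:K1} and \eqref{eq:K3} show that the terms with $\dot S_tK$ are $O(t^{-5/4}\cE^{19/20})$.
In the terms with $\dot Y_t$ we replace $\tilde Z_t$ by $\tilde Z_s$.
By \eqref{eq:gauss}, \eqref{eq:K1} and \eqref{eq:K4} the error is $O(t^{-1}s^{-1/2}\cE^{3/4})$.
What remains is $O(t^{-11/10}\cE^{1/2})$ by Proposition \ref{prop:freeze}\ref{F3}.
Hence
\begin{equation}\label{eq:step1}
\la W,Z^3\ra\equiv0 .
\end{equation}

\emph{Step 2: the quadratic term.}
We have $\frac12\la Z,HZ\ra\equiv\la Y,HK\ra+\frac12\la K,HK\ra$, and
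\[
\la Y,HK\ra=\int\la H_t\dot Y_t,K_t\ra dt+\int\la J_tH_tY_t,w_t\ra dt .
\]
In the last integral we may replace $Y_t$ by $Y_s$, because $\int t^{-1/2}s^{-1/2}\|w_t\|_2dt\lesssim\cE^{1/2}$ by \eqref{eq:w}.
Next, by differentiating $\la K-S_rK,H(K-S_rK)\ra$ in $r$, we get
\[
\frac12\la K,HK\ra=\int\la\dot S_rK,H(K-S_rK)\ra dr .
\]
With $r':=r^{5/3}$ we split $K-S_rK=\int_{r'}^\infty J_tw_tdt+(K_{r'}-S_rK)$.
Since $t\geq r'$ is equivalent to $r\leq s$, Fubini's theorem gives
\[
\frac12\la K,HK\ra=\int\la J_tH_tS_sK,w_t\ra dt+\int\la H_{r'}\dot S_rK,K_{r'}-S_rK\ra dr .
\]
By \eqref{eq:H}, \eqref{eq:K3} and \eqref{eq:K2} the last integrand is of order
\[
r^{5/3}\,r^{-7/4}\,r^{-19/20}\,\cE^{19/20}=r^{-31/30}\cE^{19/20}.
\]
Therefore
\begin{equation}\label{eq:step2}
\frac12\la Z,HZ\ra\equiv\int\la H_t\dot Y_t,K_t\ra dt+\int\la J_tH_t\tilde Z_s,w_t\ra dt .
\end{equation}

\emph{Step 3: the first logarithmic divergence.}
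We have $\|H_t\dot Y_t\|_2\lesssim t^{-1/2}$.
So, replacing $K_t$ by $S_sK$ in $\la H_t\dot Y_t,K_t\ra$ gives an error of order $t^{-1/2}s^{-19/20}\cE^{1/2}=t^{-107/100}\cE^{1/2}$.
By Proposition \ref{prop:freeze}\ref{F2},
\[
\la H_t\dot Y_t,S_sK\ra=-\lambda\beta_t\Gamma\la S_sK,W_s\ra+O(t^{-11/10}\cE^{1/4}),
\]
and by \eqref{eq:K2},
\[
\Gamma\la K,W\ra-\Gamma\la S_sK,W_s\ra=\int_s^\infty\Gamma\la\dot S_rK,W_r\ra dr=O(s^{-9/20}\cE^{1/2}).
\]
In view of \eqref{eq:beta} we obtain
\begin{equation}\label{eq:step3}
\lambda\int\la H_t\dot Y_t,K_t\ra dt\equiv-\frac{\lambda^2b}3\Gamma\la K,W\ra .
\end{equation}

\emph{Step 4: the second logarithmic divergence.}
By the definition of $l_t$,
\[
\frac12\|w_t\|_2^2+\lambda\la J_tH_t\tilde Z_s,w_t\ra=\frac12\|l_t\|_2^2-\frac{\lambda^2}2\|J_tH_t\tilde Z_s\|_2^2 .
\]
Proposition \ref{prop:freeze}\ref{F1}, \eqref{eq:K1} and \eqref{eq:K4} give
\[
\|J_tH_t\tilde Z_s\|_2^2=\beta_t\Gamma\la Z,Z\ra+O(t^{-11/10}\cE^{3/4}).
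\]
Hence
\begin{equation}\label{eq:step4}
\frac12\int\|w_t\|_2^2dt+\lambda\int\la J_tH_t\tilde Z_s,w_t\ra dt\equiv\frac12\int\|l_t\|_2^2dt-\frac{\lambda^2b}6\Gamma\la Z,Z\ra .
\end{equation}
When \eqref{eq:step0}--\eqref{eq:step4} are inserted into \eqref{eq:F0}, the terms containing $b$ cancel, and the assertion follows.
\end{proof}

\section{Bounds uniform in $N$ and in the cut-offs}\label{sec:unif}

Theorem \ref{thm:renorm} bounds $F_0-c_*$ from below.
For an upper bound we need drifts with a prescribed $l$.
Let ${\bf 1}$ be the field which equals the identity matrix at every site.

\begin{lem}\label{lem:trial}
For each $v\geq0$ there is an admissible $u^v$ with $\cE(u^v)\lesssim1+v^4$ and $F_1(u^v)\geq v^2/2-O(1)$.
\end{lem}

\begin{proof}
We have $J_t{\bf 1}=0$ for $t\geq2$, and $\int J_t^2{\bf 1}\,dt={\bf 1}$.
Consider the equation
\begin{equation}\label{eq:delay}
w_t=vJ_t{\bf 1}-\lambda J_tH_t(Y_s+S_sK_s),\qquad K_t=\int_1^tJ_rw_rdr .
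\end{equation}
Let $t_0:=2$ and $t_{k+1}:=t_k^{5/3}$.
For $t\leq t_0$ we have $S_s=0$, so that $w_t$ is explicit.
For $t\in[t_k,t_{k+1}]$ we have $s\leq t_k$.
Thus \eqref{eq:delay} is solved successively on these intervals.

Define $p_k\in(4,8]$ by $1/p_k=1/4-2^{-k-3}$, and let $n_k:=1+\sup_{t\leq t_k}\|K_t\|_{p_k}$.
Then $n_0\lesssim1+v$.
By Lemma \ref{lem:kernel} and \eqref{eq:H},
\[
\|\dot K_t\|_{p_{k+1}}\lesssim2^kt^{-2}n_k,\qquad t\in[t_k,t_{k+1}].
\]
Hence $n_{k+1}\leq(1+O(2^k/t_k))n_k$.
Since $\sum_k2^k/t_k<\infty$, we get $\|K\|_4\lesssim1+v$.
So $u^v_t:=w_t-\lambda J_tT_t$ is admissible, $l_t=vJ_t{\bf 1}$, and $\cE(u^v)\lesssim1+v^4$.

The spatial mean of $K_t$ is constant for $t\geq2$.
Therefore the spatial mean of $Z$ differs from $v{\bf 1}$ by $O(1)$ in $\|\cdot\|_2$, and $\|Z\|_2\geq v-O(1)$.
Moreover $\|w_t\|_2\lesssim(1+v)t^{-1/2}$.
The first inequality in \eqref{eq:F1} now gives $F_1(u^v)\geq v^2-O(1+v)$.
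\end{proof}

\begin{thm}\label{thm:unif}
Every $\nu\in\mathcal P_N$ is the law of a field $\phi=W+Y+K$, with $K_t$ as in Section \ref{sec:control}, such that
\begin{equation}\label{eq:unif}
\|K\|_4+\sup_{t\geq1}t^{19/20}\|K-K_t\|_2\lesssim1,
\end{equation}
where the constant depends only on $\lambda$ and $m$.
Moreover, there is $c>0$ depending only on $\lambda$ such that
\begin{equation}\label{eq:order}
\|\phi\|_2^2-a\geq c|m|-c^{-1},\qquad m\leq-1 .
\end{equation}
\end{thm}

\begin{proof}
Let $u$ be given by Proposition \ref{prop:follmer}.
By Theorem \ref{thm:renorm}, \eqref{eq:F1} and Lemma \ref{lem:trial} with $v=0$,
\[
\min\Big\{\frac12,\frac\lambda4\Big\}\cE(u)-O\big((1+|m|)\cE(u)^{19/20}\big)\leq F(u)-c_*\leq F(u^0)-c_*+1\lesssim1+|m| .
\]
Hence $\cE(u)$ is bounded in terms of $\lambda$ and $m$, and \eqref{eq:unif} follows from Lemma \ref{lem:K}.

Theorem \ref{thm:renorm} also gives $F_0(u)\geq c_*-O(1)$ and $F_0(u^v)\leq c_*+O(1+v^4)$.
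Let $m\leq-1$.
From $F(u)\leq F(u^v)+1$ we obtain
\[
F_1(u)\geq F_1(u^v)-\frac{O(1+v^4)}{|m|}\geq\frac{v^2}2-c_0\Big(1+\frac{v^4}{|m|}\Big),
\]
where $c_0$ depends only on $\lambda$.
The choice $v^2=|m|/(4c_0)$ yields \eqref{eq:order}.
\end{proof}

\begin{prop}\label{prop:four}
Let $f$ be as in Theorem \ref{thm:prop}\ref{P4}, $1\leq R\leq1/\eps$, $g:=(f_R)_\Lambda$ and $\alpha:=\int_\Lambda g\,Cg\,dx$.
If $\phi$ has the law $\nu\in\mathcal P_N$, then $\|g*\phi\|_2^2=\alpha+O(1)$ and
\[
E\Big[L^{-3}\int_\Lambda V_\alpha(g*\phi(x))dx\Big]=-\lambda(1+5N^{-2})\int_\Lambda(Cg)^4dx+O(R^{11/20}),
\]
where the constants depend only on $\lambda$, $m$ and $f$.
\end{prop}

\begin{proof}
We have $\|g\|_{L^1(\Lambda)}\lesssim1$.
By Poisson's summation formula the Fourier coefficients of $g$ are $\hat f(k/R)$.
Hence $\alpha\lesssim R$, and convolution with $g$ annihilates $Y_{R/2}$ and $K_{R/2}$.
Write $g*\phi=A_1+A_2+A_3$ with $A_1:=g*W$, $A_2:=g*Y$ and $A_3:=g*K$.
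Then $A_1(x)$ has the variance $\alpha$, and \eqref{eq:gauss} and \eqref{eq:unif} give
\[
\|A_1\|_p\lesssim R^{1/2},\quad\|A_2\|_p\lesssim R^{-1/2},\quad\|A_3\|_2\lesssim R^{-19/20},\quad\|A_3\|_4\lesssim1 .
\]
The first assertion follows.
By \eqref{eq:interp}, $z:=A_2+A_3$ satisfies $\|z\|_{20/9}\lesssim R^{-1/2}$ and $\|z\|_4\lesssim1$.
We expand $V_\alpha(A_1+z)$ by \eqref{eq:taylor}.
The term without $z$ has mean zero.
By H\"older's inequality the terms of degree $2$, $3$ and $4$ in $z$ contribute $O(1)$, $O(R^{1/2})$ and $O(1)$, and
\[
|\la T_\alpha(A_1),A_3\ra|\lesssim R^{3/2}R^{-19/20}=R^{11/20}.
\]
Finally, $A_1(x)$ and $W_t(x+y)$ have the covariance $C_tg(y)$, so that by \eqref{eq:TT}
\begin{align*}
4\la T_\alpha(A_1),A_2\ra&=-4\lambda(1+5N^{-2})\int_1^\infty\!\!\int_\Lambda\dot C_tg(y)\,(C_tg(y))^3dy\,dt\\
&=-\lambda(1+5N^{-2})\int_\Lambda(Cg)^4dy .\qedhere
\end{align*}
\end{proof}

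\section{The large $N$ limit on the lattice}\label{sec:largeN}

In this section we prove Theorem \ref{thm:lattice}.
The lattice is fixed, and constants may depend on $\Lambda$, $\lambda$ and $m$.
A \emph{trace polynomial} is a complex polynomial $G(\tau)$ in finitely many of the numbers $\tau(q)$, where $q$ runs over the words in the $X_x$.

$\mu_N$ is a model with nearest neighbour gradient interaction on an even torus, whose single-site measure has quartic decay.
We use two classical properties of such models (see \cite{FSS} and \cite{FILS}).
The first is reflection positivity: if $\theta$ is a lattice reflection and $h\in L^2(\mu_N)$ depends only on $\phi|_{\Lambda_+}$, then
\begin{equation}\label{eq:RP}
\int\overline{h(\phi\circ\theta)}\,h(\phi)\,\mu_N(d\phi)\geq0 .
\end{equation}
The second is Gaussian domination: for $\int_\Lambda g\,dx=0$, $\phi(g):=\int_\Lambda g\phi\,dx$ and $A\in\mathcal H_N$,
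\begin{equation}\label{eq:GD}
\int\exp\big(N^2\tr(A\phi(g))\big)\mu_N(d\phi)\leq\exp\Big(\frac{N^2}2\|g\|_{-1,\Lambda}^2\tr A^2\Big).
\end{equation}

For a word $q$ let $\partial_xq:=\sum_{q=q_1X_xq_2}q_1\otimes q_2$, and define
\[
\mathcal D_{x,q}(\tau):=\tau\Big(q\big(-\triangle X_x+\lambda X_x^3+c_1X_x+c_2\tau(X_x)\big)\Big)-\eps^{-3}(\tau\otimes\tau)(\partial_xq),
\]
where $c_1:=1+m-2\lambda a+\lambda^2b$ and $c_2:=-\lambda a+2\lambda^2b$.
Let $\mathfrak D$ be the set of tracial states which solve the Dyson-Schwinger equations $\mathcal D_{x,q}(\tau)=0$ for all $x$ and $q$.
It is closed and invariant under the lattice reflections.

\begin{lem}\label{lem:DS}
Every trace polynomial is bounded in $L^2(\mathbb Q_N)$ uniformly in $N$.
In particular, $\{\mathbb Q_N\}$ is tight and \eqref{eq:fact} holds.
Every limit point $\mathbb Q$ is supported in $\mathfrak D$.
\end{lem}

\begin{proof}
Let $\mathcal D^N_{x,q}$ be defined as $\mathcal D_{x,q}$, with $c_1+3\lambda^2bN^{-2}$ in place of $c_1$.
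The divergence of $\phi(x)\mapsto q(\phi)$ is $N^2(\tau_\phi\otimes\tau_\phi)(\partial_xq)$.
So, integration by parts under $\mu_N$ gives, for every trace polynomial $G$,
\begin{equation}\label{eq:ibp}
E\big[\mathcal D^N_{x,q}(\tau_\phi)G(\tau_\phi)\big]=\eps^{-3}N^{-2}E\big[\tr(q(\phi)\nabla_xG)\big].
\end{equation}
Here $\nabla_x$ is the gradient in $\phi(x)$ for the inner product $\tr(AA')$.
Note that $\tr(q\nabla_xG)$ is a trace polynomial which does not depend on $N$.

Let $n_k:=E\tr\phi(x)^{2k}$, which is independent of $x$.
We take $G=1$ and $q=X_x^{2k-1}$.
H\"older's inequality gives $n_{k+1}\leq c(n_k+kn_{k-1})$ for $k\geq1$, with $c$ independent of $N$.
Since $n_0=1$ and $n_1^2\leq n_2$, each $n_k$ is bounded uniformly in $N$.
By H\"older's inequality the same holds for all moments of trace polynomials.
Finally, \eqref{eq:ibp} with $G=\overline{\mathcal D_{x,q}}$ shows that $E|\mathcal D_{x,q}(\tau_\phi)|^2=O(N^{-2})$.
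\end{proof}

The next lemma says that the Dyson-Schwinger equations can be solved from Cauchy data.

\begin{lem}\label{lem:cauchy}
Let $\Sigma$ be the union of two adjacent lattice planes orthogonal to a coordinate axis.
For every trace polynomial $G$ there is a trace polynomial $G'$, involving only words in $\{X_x;x\in\Sigma\}$, such that $G=G'$ on $\mathfrak D$.
\end{lem}

\begin{proof}
We may assume that $\Sigma=\{x_1\in\{0,\eps\}\}$.
Let $x_1=j\eps$ with $0\leq j<L/\eps$.
We give the letter $X_x$ the weight $0$ if $j\leq1$, and the weight $4^j$ if $j\geq2$.
The weight of a word is the sum of the weights of its letters.

Up to a cyclic permutation, a word of positive weight has the form $qX_y$ with $y_1=j\eps$ and $j\geq2$.
Let $x:=y-\eps e_1$.
The equation $\mathcal D_{x,q}(\tau)=0$ contains $\tau(qX_y)$ with the coefficient $-\eps^{-2}$.
Every other word in this equation is a subword of $q$, or the letter $X_x$, or $q$ followed by at most three letters from the planes $j-1$ and $j-2$.
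Since $3\cdot4^{j-1}<4^j$, all these words have smaller weight than $qX_y$.
The assertion follows by induction on the weight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
The tightness and \eqref{eq:fact} are contained in Lemma \ref{lem:DS}.
Let $\mathbb Q$ be a limit point.
We shall express \ref{L1}--\ref{L4} by closed conditions on $\tau$ which hold $\mathbb Q$-almost surely.
They then hold at every point of the support of $\mathbb Q$.

\ref{L1}
Let $\theta$ be a lattice reflection.
Let the polynomial $P$ and the trace polynomial $G$ involve only sites in $\Lambda_+$.
We apply \eqref{eq:RP} to $h(\phi)=G(\tau_\phi)P(\phi)_{ij}$, sum over $i$ and $j$, and let $N\to\infty$.
This gives
\begin{equation}\label{eq:RPQ}
\int\overline{G(\tau\circ\theta)}\,G(\tau)\,\tau((\theta P)^*P)\,\mathbb Q(d\tau)\geq0 .
\end{equation}
The set $\Lambda_+$ contains two adjacent planes, and both $\tau$ and $\tau\circ\theta$ belong to $\mathfrak D$ almost surely.
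Hence, by Lemma \ref{lem:cauchy}, \eqref{eq:RPQ} holds for \emph{every} trace polynomial $G$.
For a word $q$ take $G(\tau):=\tau(q)-\tau(\theta q)$ and $P:=1$.
Since $G(\tau\circ\theta)=-G(\tau)$, we get $\int|G|^2d\mathbb Q\leq0$.
Thus $\tau\circ\theta=\tau$ almost surely.
A translation by one lattice step is a product of two lattice reflections, and \ref{L1} follows.

\ref{L2}
By \ref{L1}, $n_k:=\tau(X_x^{2k})$ is independent of $x$.
From $|\tau(X_x^{2i+1})|\leq(n_in_{i+1})^{1/2}$ we get
\[
|(\tau\otimes\tau)(\partial_xX_x^{2k-1})|\leq2\sum_{i+j=k-1}n_in_j .
\]
H\"older's inequality passes to the limit from the matrices, and gives $|\tau(X_x^{2k-1}X_y)|\leq n_k$ and $|\tau(X_x^{2k-1})\tau(X_x)|\leq n_k$.
So the equation with $q=X_x^{2k-1}$ yields
\[
n_{k+1}\leq c\Big(n_k+\sum_{i+j=k-1}n_in_j\Big),\qquad k\geq1,
\]
with a deterministic $c\geq1$.
As $n_1^2\leq n_2$, we have $n_1\leq2c$.
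By induction $n_k\leq(2c)^k{\rm Cat}_k\leq(8c)^k$, where ${\rm Cat}_k$ are the Catalan numbers.
Since $\tau$ is tracial, this means that $\|X_x\|^2\leq8c$.
In particular $\mathbb Q$ has compact support.

\ref{L3}
By \ref{L1} and \eqref{eq:RPQ}, $\int|G(\tau)|^2\tau((\theta P)^*P)\mathbb Q(d\tau)\geq0$ for all trace polynomials $G$.
By the Stone-Weierstrass theorem this extends to all continuous $G$.
Hence $\tau((\theta P)^*P)\geq0$ almost surely.

\ref{L4}
Let $\|g\|_{-1,\Lambda}=1$ and $\gamma\in(0,1)$.
Integrating \eqref{eq:GD} over a Gaussian matrix $A$ of variance $\gamma$, we get
\[
\int\exp\Big(\frac{\gamma N^2}2\tr\phi(g)^2\Big)\mu_N(d\phi)\leq(1-\gamma)^{-N^2/2}.
\]
Taking $\gamma$ small, we see that $\mu_N(\tr\phi(g)^2>1+\delta)\to0$ for every $\delta>0$.
This gives the first bound.
Next, \eqref{eq:GD} with $A=\pm3vv^*$ gives $\mu_N(|v^*\phi(g)v|>3)\leq2e^{-9N/2}$ for each unit vector $v\in\mathbb C^N$.
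The unit sphere has a $\frac14$-net with at most $81^N$ points, and $\|\phi(g)\|$ is at most twice the maximum of $|v^*\phi(g)v|$ over this net.
Since $81e^{-9/2}<1$, we have $\mu_N(\|\phi(g)\|>6)\to0$.
Hence $\tau(X(g)^{2k})\leq6^{2k}$ for all $k$, almost surely.
\end{proof}

\section{The continuum master fields and their properties}\label{sec:cont}

\subsection{Removal of the cut-offs}

We first transfer the bounds of Section \ref{sec:unif} to each single master field.

\begin{prop}\label{prop:transfer}
Let $\tau\in\mathfrak M_\Lambda$.
With constants independent of $\Lambda$ and $\tau$, the following hold.
\begin{enumerate}
\item\label{T1} $\tau(M_\Lambda^4)\lesssim1$.
\item\label{T2} $\tau(M_\Lambda^2)\geq c|m|-c^{-1}$ for $m\leq-1$, where $c>0$ depends only on $\lambda$.
\item\label{T3} For $R$, $g$ and $\alpha$ as in Proposition \ref{prop:four},
\[
\tau(X(g))=0,\quad\tau(X(g)^2)=\alpha+O(1),\quad\kappa_4(X(g))=-\lambda\int_\Lambda(Cg)^4dx+O(R^{11/20}).
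\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tau$ be in the support of the limit point $\mathbb Q$.
Let $\mathcal O_k$ be the open set of the tracial states which differ from $\tau$ by less than $1/k$ on all words of length at most $k$.
Then $\mathbb Q(\mathcal O_k)>0$.
So there are $N_k\to\infty$ such that $\nu_k:=\mu_{N_k}(\,\cdot\,|\tau_\phi\in\mathcal O_k)$ belongs to $\mathcal P_{N_k}$.
For every trace polynomial $G$,
\begin{equation}\label{eq:cond}
\lim_{k\to\infty}\int G(\tau_\phi)\nu_k(d\phi)=G(\tau).
\end{equation}

The spatial mean of $W$ has the variance $L^{-3}\leq1$.
Hence \ref{T1} follows from \eqref{eq:cond}, \eqref{eq:gauss} and \eqref{eq:unif}.

By translation invariance, $\tau(X_0^2)=\tau(M_\Lambda^2)+\tau((X_0-M_\Lambda)^2)$.
Theorem \ref{thm:lattice}\ref{L4} gives
\[
\tau((X_0-M_\Lambda)^2)\leq L^{-3}\sum_{k\neq0}\frac1{|k|_\eps^2}\leq a+L^{-3}\sum_{k\neq0}\frac1{|k|_\eps^2(1+|k|_\eps^2)}=a+O(1),
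\]
with an absolute constant.
On the other hand, \eqref{eq:order} and \eqref{eq:cond} give $\tau(X_0^2)-a\geq c|m|-c^{-1}$.
This proves \ref{T2}.

We have $\tau(X(g))=0$, because $\int_\Lambda g\,dx=0$ and $\tau$ is translation invariant.
Therefore, by \eqref{eq:cond}, the two expectations in Proposition \ref{prop:four} converge to $\tau(X(g)^2)$ and to
\[
\tau(X(g)^4)-4\alpha\tau(X(g)^2)+2\alpha^2=\kappa_4(X(g))+2\big(\tau(X(g)^2)-\alpha\big)^2 .
\]
This proves \ref{T3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit} and Theorem \ref{thm:prop}\ref{P1}]
For $f\in\mathcal S$ let $|f|_*:=\sup_k(1+|k|)^4|\hat f(k)|$.
We have $\Psi_\Lambda(f)=X(g)$, where $g$ is $f_\Lambda$ minus its mean.
By Poisson's summation formula
\[
\|g\|_{-1,\Lambda}^2=L^{-3}\sum_{k\neq0}|k|_\eps^{-2}\Big|\sum_{j\in\mathbb Z^3}\hat f(k+2\pi j/\eps)\Big|^2 .
\]
The inner sum is $O(|f|_*(1+|k|)^{-4})$.
Hence $\|g\|_{-1,\Lambda}\lesssim|f|_*$ uniformly in $\Lambda$, and $\|g\|_{-1,\Lambda}\to\|f\|_{-1}$ as $\eps\to0$ and $L\to\infty$.
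By Theorem \ref{thm:lattice}\ref{L4}, $\|\Psi_{\Lambda_n}(f)\|\lesssim|f|_*$.
Also $\|\arctan M_{\Lambda_n}\|\leq\pi/2$.

Since $\mathcal S$ is separable, all joint moments converge along a diagonal subsequence.
The limit is a tracial state with exponentially bounded moments.
The GNS construction gives $(\mathcal M,\tau)$, the operators $\Psi(f)$ with the bounds in Theorem \ref{thm:prop}\ref{P1}, and a self-adjoint operator $\Theta$ corresponding to $\arctan M_{\Lambda_n}$.
The spectral distribution of $\arctan M_{\Lambda_n}$ converges weakly to that of $\Theta$.
By Proposition \ref{prop:transfer}\ref{T1}, the latter has no atoms at $\pm\pi/2$, and $M:=\tan\Theta$ belongs to $L^4(\mathcal M,\tau)$.
The same bound gives
\begin{equation}\label{eq:M2}
\tau(M^2)=\lim_{n\to\infty}\tau_n(M_{\Lambda_n}^2)
\end{equation}
along the subsequence.
\end{proof}

\subsection{Invariance and reflection positivity}

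\begin{proof}[Proof of Theorem \ref{thm:prop}\ref{P2}]
The reflections in the coordinate planes are symmetries of $\Lambda_n$.
So is the translation by a vector with dyadic rational coordinates, for large $n$.
These maps leave $M_{\Lambda_n}$ fixed, and for them the assertion follows from Theorem \ref{thm:lattice}\ref{L1}.
It extends to all translations, because $\Psi$ is norm continuous by Theorem \ref{thm:prop}\ref{P1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prop}\ref{P3}]
Let $\Lambda_+=\{0\leq x_i\leq L/2\}$.
The operator $M_\Lambda$ is not localized in $\Lambda_+$, so we replace it by the mean $M'_\Lambda$ of $X_x$ over the plane $\{x_i=0\}$.
By Theorem \ref{thm:lattice}\ref{L4},
\[
\|M'_\Lambda-M_\Lambda\|^2\leq36L^{-3}\sum_{k\neq0,\ k\parallel e_i}|k|_\eps^{-2}\lesssim L^{-1}.
\]
Let $P_n$ be obtained from $P$ by substituting $\arctan M'_{\Lambda_n}$ for $\arctan M$, and $\int_{\Lambda_n}f_{\Lambda_n}(x)(X_x-M'_{\Lambda_n})dx$ for $\Psi(f)$.
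For large $n$, $P_n$ is a norm limit of polynomials in $\{X_x;x\in\Lambda_+\}$.
Hence $\tau_n((\theta P_n)^*P_n)\geq0$ by Theorem \ref{thm:lattice}\ref{L3}.
The map $\arctan$ is $1$-Lipschitz on self-adjoint operators for the $L^2(\tau_n)$-norm, and all factors in $P_n$ are uniformly bounded.
Therefore $\tau_n((\theta P_n)^*P_n)\to\tau((\theta P)^*P)$.
\end{proof}

\subsection{Non-semicircularity}

\begin{proof}[Proof of Theorem \ref{thm:prop}\ref{P4}]
Fix $R\geq1$.
We have $\Phi(f_R)=\Psi(f_R)$.
For large $n$ we also have $\Psi_{\Lambda_n}(f_R)=X(g)$ with $g=(f_R)_{\Lambda_n}$.
In momentum space, $\alpha$ and $\int_{\Lambda_n}(Cg)^4dx$ are Riemann sums over a fixed compact set.
They converge to $\int f_R\,\mathcal Cf_R\,dx$ and $\int(\mathcal Cf_R)^4dx$.
So the two estimates follow from Proposition \ref{prop:transfer}\ref{T3}.
By scaling,
\[
R^{-1}\int(\mathcal Cf_R)^4dx=\int\big((R^{-2}-\triangle_{\R^3})^{-1}f\big)^4dx ,
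\]
and \eqref{eq:k4} follows because $\hat f$ vanishes near $0$.
A centred semicircular element has $\kappa_4=0$.
Hence $\Phi(f_R)$ is not semicircular for large $R$.
\end{proof}

\subsection{Long-range order}

\begin{proof}[Proof of Theorem \ref{thm:prop}\ref{P5}]
Let $g_x:=g(\cdot-x)$.
By the Riemann-Lebesgue lemma, $g_x\to0$ weakly with respect to $\|\cdot\|_{-1}$ as $|x|\to\infty$.
By Theorem \ref{thm:prop}\ref{P1}, $\Psi(g_x)\to0$ weakly in $L^2(\mathcal M,\tau)$.
By Theorem \ref{thm:prop}\ref{P2}, $\tau(M\Psi(g_x))$ is independent of $x$, and hence it is zero.
In the same way $\tau(M\Psi(f))=0$.
Thus
\[
\tau(\Phi(f)\Phi(g_x))=\tau(M^2)\int f\,dy\int g\,dy+\tau(\Psi(f)\Psi(g_x)),
\]
and the last term tends to $0$.
The lower bound on $\tau(M^2)$ follows from \eqref{eq:M2} and Proposition \ref{prop:transfer}\ref{T2}.
\end{proof}

\end{document}
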